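# Banach spaces all of whose duals have the Daugavet property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the problem of whether a bidual Banach space can have the Daugavet property. Both $L_1[0,1]$ and the space of continuous functions on the Cantor set admit 3-equivalent norms for which all iterated duals have the Daugavet property. The constant 3 is optimal, already for the bidual. An equivalent norm whose iterated duals all have the Daugavet property exists on every separable space containing $C[0,1]$ or a complemented copy of $L_1[0,1]$. We also construct an example with the Schur property. All results hold for real and for complex scalars.

## 1. Introduction

A Banach space $X$ has the *Daugavet property* (DPr) if $\|\mathrm{Id}+T\|=1+\|T\|$ for every rank-one operator $T$ on $X$. Dantas, Martín and Perreau [5] proved that the same equation then holds for all weakly compact polynomials.

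The DPr passes from $X^*$ to $X$, but not conversely. A long-standing problem asks how far up the sequence of duals it can persist (see [16, Section 6] and the monograph [10]):

> Is there a Banach space $X$ such that $X^{**}$ has the Daugavet property?

### Previous results

The known examples stop at the first dual. Both $X$ and $X^*$ have the DPr when $X$ is an atomless $L_1$-space, the predual of a diffuse von Neumann algebra [14], or the Lipschitz-free space over a length space [6, 9].

Several other old problems of the theory were settled in 2026. Hamad separated the DPr from the weak operator Daugavet property [7], and showed that it is not preserved by injective or projective tensor squares [8]. Dantas, Kaasik and Perreau [4] found strictly convex and smooth renormings of $L_1$ whose duals have the DPr. They observe that the biduals fail it.

For biduals, renorming theorems are known for weaker properties. Langemets and López-Pérez [13] proved that every separable space containing $\ell_1$ has an equivalent norm with octahedral bidual.

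We shall also strengthen two results about the space itself. Every separable space containing $C[0,1]$ has an equivalent norm with the DPr [10, Corollary 8.4.12], and there is a space with both the DPr and the Schur property [12].

### New results

Call $X$ *permanently Daugavet* if $X$, and every space obtained from it by finitely many passages to a dual or an ultrapower, has the DPr. In particular, $X,X^*,X^{**},X^{***},\dots$ then all have the DPr, and hence the polynomial DPr by [5]. Let $\Delta$ denote the Cantor set.

**Theorem 1.** *Let $X$ be $L_1[0,1]$ or $C(\Delta)$, with its usual norm $\|\cdot\|$. There is a norm with*
$$\|x\|\le |||x|||\le 3\|x\|\qquad(x\in X)$$
*for which $X$ is permanently Daugavet. If $3$ is replaced by a smaller constant, no such norm has a bidual with the DPr.*

**Theorem 2.** *A Banach space $X$ has an equivalent permanently Daugavet norm in each of the following cases:*

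1. *$X$ is separable and contains an isomorphic copy of $C[0,1]$;*
2. *$X$ is separable and contains a complemented isomorphic copy of $L_1[0,1]$;*
3. *$X$ embeds isomorphically in $\ell_\infty$ and contains an isomorphic copy of $\ell_\infty$.*

Some size restriction is necessary here: every Banach space embeds in a space that has no Daugavet renorming [8].

**Theorem 3.** *Every nonzero Banach space is isometric to a 1-complemented subspace of a permanently Daugavet space of the same density character.*

**Theorem 4.** *There is a separable permanently Daugavet space with the Schur property.*

Thus even the DPr of all duals does not force a copy of $L_1$, $c_0$ or $\ell_2$.

In Section 2 we introduce a strengthening of the DPr that treats $B_X$ and $B_{X^*}$ symmetrically and therefore passes to duals. The task is then to show that some space has it. Sections 3–5 do this with an explicit norm built from Riesz products. Section 6 gives a second, independent construction, which proves Theorem 4.

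**Notation.** $\mathbb T$ is the set of scalars of modulus one. We write $\mathbb E_i x_i=\frac1n\sum_{i=1}^n x_i$. For sets, $\mathbb E_iU_i=\{\mathbb E_ix_i: x_i\in U_i\}$. Standard facts on classical spaces can be found in [1].

## 2. A self-dual form of the Daugavet property

**Definition.** A Banach space $X$ has *property (D)* if for every $\varepsilon>0$ there are $n\in\mathbb N$ and sets $U_1,\dots,U_n\subset B_X$ and $V_1,\dots,V_n\subset B_{X^*}$ such that

- (D1) $\operatorname{Re}f(x)\ge1-\varepsilon$ whenever $1\le i\le n$, $x\in U_i$ and $f\in V_i$;
- (D2) $B_X\subset \mathbb E_iU_i+\varepsilon B_X$;
- (D3) $B_{X^*}\subset\mathbb E_iV_i+\varepsilon B_{X^*}$.

As in the uniform Daugavet property of [2], the length of the averages depends only on $\varepsilon$. Here, in addition, the sets are fixed in advance and both balls are decomposed.

Call $\mathcal N\subset B_{X^*}$ *norming* if $\|x\|=\sup_{f\in\mathcal N}\operatorname{Re}f(x)$ for all $x\in X$.

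**Lemma 5.** *Let $\mathcal N\subset B_{X^*}$ be norming. Suppose that for arbitrarily small $\eta>0$ there are $n$ and sets $U_i\subset(1+\eta)B_X$, $V_i\subset\mathcal N$ $(1\le i\le n)$ with*
$$\operatorname{Re}f(x)\ge1-\eta\quad(x\in U_i,\ f\in V_i),$$
$$B_X\subset\mathbb E_iU_i+\eta B_X,\qquad \mathcal N\subset\mathbb E_iV_i+\eta B_{X^*}.$$
*Then $X$ has (D). If $X$ is the dual of a Banach space $X_*$ and $\mathcal N\subset X_*$, then $X_*$ also has (D).*

*Proof.* Put $U_i'=(1+\eta)^{-1}U_i$, and let $V_i'$ be the weak\* closed convex hull of $V_i$. These sets satisfy (D1) and (D2) with $\varepsilon=2\eta$. The set $\mathbb E_iV_i'+\eta B_{X^*}$ is convex, weak\* compact, and contains $\mathcal N$. By Hahn–Banach it contains $B_{X^*}$, which gives (D3).

If $\mathcal N\subset X_*$, then $B_{X_*}$ is the norm closed convex hull of $\mathcal N$. Hence
$$B_{X_*}\subset\mathbb E_i\operatorname{conv}V_i+2\eta B_{X_*}.$$
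The sets $\operatorname{conv}V_i\subset B_{X_*}$ and $U_i'\subset B_X$ therefore witness (D) for $X_*$. ∎

**Proposition 6.** *Property (D) implies the DPr and passes to duals and ultrapowers. Hence every space with (D) is permanently Daugavet.*

*Proof.* Fix $\varepsilon>0$ and sets $U_i,V_i$ as in the definition.

*The DPr.* By [11, Lemma 2.2], $X$ has the DPr if and only if, for all $x\in S_X$, $f\in S_{X^*}$ and $\eta>0$, some $y\in B_X$ satisfies $\operatorname{Re}f(y)\ge1-\eta$ and $\|x+y\|\ge2-\eta$.

Given $x$ and $f$, choose $y\in B_X$ with $\operatorname{Re}f(y)\ge1-\varepsilon$, and $g\in B_{X^*}$ with $g(x)=1$. Choose $y_i\in U_i$ and $g_i\in V_i$ whose averages are within $\varepsilon$ of $y$ and $g$, respectively. Then
$$\mathbb E_i\operatorname{Re}\big(f(y_i)+g_i(x)\big)\ge2-3\varepsilon.$$
For some $i$, both $\operatorname{Re}f(y_i)$ and $\operatorname{Re}g_i(x)$ are therefore at least $1-3\varepsilon$. By (D1),
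$$\|x+y_i\|\ge\operatorname{Re}g_i(x+y_i)\ge2-4\varepsilon.$$

*Duals.* By Goldstine's theorem, $B_X$ is a norming subset of $B_{X^{**}}$. Apply Lemma 5 to $X^*$ with $\mathcal N=B_X$, exchanging the roles of $U_i$ and $V_i$.

*Ultrapowers.* The functionals $(x_\alpha)\mapsto\lim_{\mathcal U}f_\alpha(x_\alpha)$, with all $f_\alpha\in B_{X^*}$, form a norming set for the ultrapower $X_{\mathcal U}$. Apply Lemma 5 to the sets of families with all entries in $U_i$, respectively in $V_i$. Its hypotheses hold coordinatewise. ∎

## 3. A lemma on Riesz products

Let $\Omega=\{-1,1\}^{\mathbb N}\times\{-1,1\}^{\mathbb N}$, with its uniform product probability $\nu$. Denote the two sequences of coordinate functions by $(r_j^+)$ and $(r_j^-)$. We identify the signs $\pm$ with the numbers $\pm1$.

For $s=\pm1$, let $\mathcal D_s$ be the set of finite Riesz products
$$g=\prod_j(1+p_jr_j^s),$$
where $p_j\in[-\frac12,\frac12]$ and only finitely many $p_j$ are nonzero. Each such $g$ is a probability density. Under $g\,d\nu$ all coordinates are independent, $r_j^s$ has mean $p_j$, and $r_j^{-s}$ has mean zero. Note that $1\in\mathcal D_+\cap\mathcal D_-$.

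The next lemma says that a signal written on a few randomly chosen coordinates can be read reliably by someone who knows those coordinates, although it barely changes the measure on average.

**Lemma 7.** *For every $\delta>0$ there are continuous functions $S_1,\dots,S_n:\Omega\to[-1,1]$ with the following properties.*

*(a) $\mathbb E_i|S_i(\omega)|\le\delta$ for every $\omega$, and $\int|S_i|\,d\nu\le\delta$ for every $i$.*

*(b) For every $i$, $s$ and $g\in\mathcal D_s$ there is $a\in[0,\frac12]$ with $\int|S_i-sa|\,g\,d\nu\le\delta$.*

*(c) For every $s$, $g\in\mathcal D_s$ and $a\in[0,\frac12]$ there are $g_1,\dots,g_n\in\mathcal D_s$ with*
$$\|\mathbb E_ig_i-g\|_{L_1(\nu)}\le\delta,\qquad \int|S_i-sa|\,g_i\,d\nu\le\delta\quad(1\le i\le n).$$

*Proof.* Choose an integer $q$ with $2/\sqrt q\le\delta$, and then an integer $L$ with $(1+\frac1{3L})^q-1\le\delta^2$. Let $J_1,\dots,J_q\subset\mathbb N$ be disjoint sets of size $L$. The index $i$ runs through the $n=(2L)^q$ tuples
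$$i=(j_1,\dots,j_q;\sigma_1,\dots,\sigma_q),\qquad j_l\in J_l,\quad\sigma_l=\pm1.$$
Put
$$T_i^s=\frac1q\sum_{l=1}^q\sigma_lr^s_{j_l},\qquad S_i=|T_i^+|-|T_i^-|.$$
Averaging over the signs gives $\mathbb E_i|T_i^s(\omega)|^2=1/q$ for every $\omega$. This proves the first part of (a).

Let $g\in\mathcal D_s$ have coefficients $p_j$. Under $g\,d\nu$, the variable $T_i^s$ has mean $b=\frac1q\sum_l\sigma_lp_{j_l}$, the variable $T_i^{-s}$ has mean zero, and both have variance at most $1/q$. Since
$$\big|S_i-s|b|\big|\le|T_i^s-b|+|T_i^{-s}|,$$
we get
$$\int\big|S_i-s|b|\big|\,g\,d\nu\le 2/\sqrt q\le\delta.\tag{1}$$
This proves (b). The case $g=1$ gives the second part of (a).

For (c), obtain $g_i$ from $g$ by replacing $p_{j_l}$ with $\sigma_la$ for $l=1,\dots,q$. The corresponding mean $b$ equals $a$, so (1) gives the second estimate in (c).

Averaging first over the signs and then over the positions gives
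$$\mathbb E_ig_i=g\prod_{l=1}^qH_l,\qquad H_l=\frac1L\sum_{j\in J_l}\frac1{1+p_jr_j^s}.$$
Under $g\,d\nu$, the variables $(1+p_jr_j^s)^{-1}$ are independent, with mean $1$ and variance $p_j^2/(1-p_j^2)\le1/3$. So the $H_l$ are independent, with mean $1$ and second moment at most $1+\frac1{3L}$. Therefore
$$\|\mathbb E_ig_i-g\|_1^2\le\int\Big(\prod_lH_l-1\Big)^2g\,d\nu\le\Big(1+\frac1{3L}\Big)^q-1\le\delta^2.\qquad∎$$

## 4. The norm

Let $\Sigma=\Omega^{\mathbb N}$ and $\mu=\nu^{\otimes\mathbb N}$. We treat two settings together, each with a nonempty parameter set $\Gamma$.

- **(C)** $\Gamma$ is a compact Hausdorff space, and $Z=C(\Gamma\times\Sigma)$.
- **(L)** $\Gamma$ is an at most countable set with counting measure, and $Z=L_\infty(\Gamma\times\Sigma)$.

In case (L), pointwise statements are understood almost everywhere. For Theorem 1 it suffices to take $\Gamma$ to be a single point.

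For $\xi=(\gamma,\omega_1,\omega_2,\dots)\in\Gamma\times\Sigma$ and $\omega\in\Omega$, write
$$\omega\xi=(\gamma,\omega,\omega_1,\omega_2,\dots).$$
The map $(\omega,\xi)\mapsto\omega\xi$ is a homeomorphism of $\Omega\times(\Gamma\times\Sigma)$ onto $\Gamma\times\Sigma$, and it preserves measure in case (L). For $g\in\mathcal D_+\cup\mathcal D_-$, define a contraction $P_g$ on $Z$ by
$$P_gx(\xi)=\int_\Omega x(\omega\xi)\,g(\omega)\,d\nu(\omega).$$
Our norm is
$$|||x|||=\sup\big\{\|x+2sP_gx\|_\infty:\ s=\pm1,\ g\in\mathcal D_s\big\}.\tag{2}$$
Since $g=1$ is allowed with both signs,
$$\|x\|_\infty\le|||x|||\le3\|x\|_\infty.\tag{3}$$

Let $Z_0\subset Z$ consist of the functions depending only on $\gamma$. Let $M:Z\to Z_0$ be the projection
$$Mx(\gamma)=\int_\Sigma x(\gamma,\cdot)\,d\mu.$$

In case (L), $P_g$ is the adjoint of the operator on $L_1(\Gamma\times\Sigma)$ that sends $h$ to the function $\omega\xi\mapsto g(\omega)h(\xi)$. Thus (2) is weak\* lower semicontinuous. It is therefore the dual of a norm $|||\cdot|||_*$ on $L_1(\Gamma\times\Sigma)$, and
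$$\tfrac13\|h\|_1\le|||h|||_*\le\|h\|_1.$$

**Theorem 8.** *Every closed subspace $X$ with $\ker M\subset X\subset Z$ has property (D) in the norm (2). In case (L), if moreover $X=N^\perp$ for a closed subspace $N\subset L_1(\Gamma\times\Sigma)$, then the quotient of $(L_1(\Gamma\times\Sigma),|||\cdot|||_*)$ by $N$ also has (D).*

We use two auxiliary functions on $\mathbb R$:
$$u(t)=\max\{-1,\min\{1,4t\}\},\qquad e(t)=\begin{cases}\cos(8\pi t)&\text{for real scalars},\\ \exp(8\pi\sqrt{-1}\,|t|)&\text{for complex scalars}.\end{cases}$$
The function $u$ is odd, 4-Lipschitz, and equal to $1$ on $[\frac14,\frac12]$. The function $e$ is even and $8\pi$-Lipschitz, $|e|\le1$, and $e([\frac14,\frac12])\supset\mathbb T$.

The main step is the following decomposition of the unit ball.

**Lemma 9.** *Let $\delta$ and $S_1,\dots,S_n$ be as in Lemma 7. For every $y\in Z$ with $|||y|||\le1$ there are $y_1,\dots,y_n\in Z$ such that:*

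*(i) $My_i=My$ and $|||y_i|||\le1+100\delta$ for all $i$;*

*(ii) $|||\mathbb E_iy_i-y|||\le100\delta$;*

*(iii) if $g\in\mathcal D_s$, $a\in[\frac14,\frac12]$ and $\int|S_i-sa|\,g\,d\nu\le\delta$, then*
$$\|y_i+2sP_gy_i-e(a)\|_\infty\le100\delta.$$

*Proof.* By (3), $\|y\|_\infty\le1$. In the first two steps we fix $i$ and write $S=S_i$ and $\lambda=|u\circ S|$.

**Step 1: two fixed points.** Define $\rho,z\in Z$ by the equations
$$\rho(\omega\xi)=\lambda(\omega)+\tfrac12\big(1-\lambda(\omega)\big)\rho(\xi),\tag{4}$$
$$z(\omega\xi)=\big(1-\lambda(\omega)\big)\big(1-\rho(\xi)\big)y(\omega\xi)+\tfrac12u(S(\omega))\big(e(S(\omega))-z(\xi)\big).\tag{5}$$
The right side of (4) defines a $\frac12$-contraction, for the supremum norm, of the set of $[0,1]$-valued elements of $Z$. Hence (4) has a solution with $0\le\rho\le1$.

The right side of (5) is a $\frac12$-contraction in $z$. It preserves the set $\{\|z\|_\infty\le1\}$, because on this set its modulus is at most $(1-\lambda)+\lambda$. Hence (5) has a solution with $\|z\|_\infty\le1$.

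By (4), $1-\rho(\omega\xi)=(1-\lambda(\omega))(1-\frac12\rho(\xi))$. Consequently
$$z(\omega\xi)-\big(1-\rho(\omega\xi)\big)y(\omega\xi)=-\tfrac12\big(1-\lambda(\omega)\big)\rho(\xi)y(\omega\xi)+\tfrac12u(S(\omega))\big(e(S(\omega))-z(\xi)\big).$$
The right side has modulus at most $\frac12(1-\lambda(\omega))\rho(\xi)+\lambda(\omega)=\rho(\omega\xi)$. We have proved
$$|z-(1-\rho)y|\le\rho,\qquad\text{and hence}\qquad|z-y|\le2\rho.\tag{6}$$

**Step 2: the norm of $z$.** Suppose $g\in\mathcal D_s$ and $a\in[0,\frac12]$ satisfy $\int|S-sa|\,g\,d\nu\le\delta$. Put $\alpha=u(a)\in[0,1]$. For fixed $\omega$ and $\xi$, the function
$$t\mapsto(1-|u(t)|)(1-\rho(\xi))y(\omega\xi)+\tfrac12u(t)\big(e(t)-z(\xi)\big)$$
has Lipschitz constant at most $8+4\pi<21$, and its value at $t=S(\omega)$ is $z(\omega\xi)$. Replace $S(\omega)$ by $sa$ and integrate against $g\,d\nu$. This gives
$$\Big\|P_gz-(1-\alpha)(1-\rho)P_gy-\tfrac12s\alpha\big(e(a)-z\big)\Big\|_\infty\le21\delta.$$
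Multiplying by $2s$ and rearranging, we obtain
$$\Big\|z+2sP_gz-(1-\alpha)\big[z+2s(1-\rho)P_gy\big]-\alpha e(a)\Big\|_\infty\le42\delta.\tag{7}$$
By (6) and $|||y|||\le1$, the term in square brackets satisfies
$$\big|z+2s(1-\rho)P_gy\big|\le|z-(1-\rho)y|+(1-\rho)\,|y+2sP_gy|\le1.$$
Thus $\|z+2sP_gz\|_\infty\le1+42\delta$. Lemma 7(b) supplies a suitable $a$ for every $s$ and $g$, so
$$|||z|||\le1+42\delta.\tag{8}$$
If $a\ge\frac14$, then $\alpha=1$, and (7) becomes
$$\|z+2sP_gz-e(a)\|_\infty\le42\delta.\tag{9}$$

**Step 3: averaging.** We now write $\rho_i,z_i$ for the functions just constructed. By (4),
$$0\le\rho_i(\omega\xi)\le4|S_i(\omega)|+\tfrac12\rho_i(\xi).$$
Average this inequality over $i$, or apply $M$ to it, and use Lemma 7(a). This gives
$$\|\mathbb E_i\rho_i\|_\infty\le8\delta,\qquad\|M\rho_i\|_\infty\le8\delta.$$
By (6) and (3),
$$|||\mathbb E_iz_i-y|||\le48\delta,\qquad|||M(z_i-y)|||\le48\delta.$$
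Set $y_i=z_i-M(z_i-y)$. Then $My_i=My$, and the remaining assertions follow from these two estimates, (8) and (9). ∎

*Proof of Theorem 8.* Let $\mathcal L$ be the set of point evaluations in case (C), and the set of averages over sets of finite positive measure in case (L). In both cases $\ell(1)=1$ for $\ell\in\mathcal L$, and $\|x\|_\infty=\sup_{\ell\in\mathcal L}|\ell(x)|$. Hence the functionals
$$f_{\zeta,\ell,s,g}(x)=\zeta\,\ell(x+2sP_gx)\qquad(\zeta\in\mathbb T,\ \ell\in\mathcal L,\ s=\pm1,\ g\in\mathcal D_s)$$
form a norming set $\mathcal N$ for $(X,|||\cdot|||)$. In case (L) they are weak\* continuous.

Fix $\delta>0$ and take $S_1,\dots,S_n$ from Lemma 7. Let $U_i$ be the set of all vectors $y_i$ produced by Lemma 9 as $y$ ranges over $B_X$. Since $y_i-y\in\ker M\subset X$, we have
$$U_i\subset(1+100\delta)B_X,\qquad B_X\subset\mathbb E_iU_i+100\delta B_X.$$
Let $V_i$ consist of those $f_{\zeta,\ell,s,g}$ for which some $a\in[\frac14,\frac12]$ satisfies
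$$\zeta e(a)=1\quad\text{and}\quad\int|S_i-sa|\,g\,d\nu\le\delta.$$
By Lemma 9(iii), $|f(x)-1|\le100\delta$ for all $x\in U_i$ and $f\in V_i$.

Finally, let $f=f_{\zeta,\ell,s,g}\in\mathcal N$. Choose $a\in[\frac14,\frac12]$ with $e(a)=\bar\zeta$, and take $g_1,\dots,g_n$ from Lemma 7(c). Then $f_i=f_{\zeta,\ell,s,g_i}$ belongs to $V_i$, and
$$|(\mathbb E_if_i-f)(x)|\le2\|\mathbb E_ig_i-g\|_1\|x\|_\infty\le2\delta\,|||x|||.$$
Both assertions now follow from Lemma 5 with $\eta=100\delta$. ∎

## 5. Proofs of Theorems 1, 2 and 3

By Proposition 6, for the existence statements it suffices to produce norms with property (D).

*Proof of Theorem 1.* Let $\Gamma$ be a single point. Then $\Sigma$ is homeomorphic to $\Delta$, and $L_1(\Sigma,\mu)$ is isometric to $L_1[0,1]$. By Theorem 8 with $X=Z$, the norm $|||\cdot|||$ on $C(\Sigma)$ and the norm $3|||\cdot|||_*$ on $L_1(\Sigma,\mu)$ have (D). They satisfy the required inequalities.

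For optimality, suppose that $\|\cdot\|\le\|\cdot\|'\le c\|\cdot\|$ on $X$, and that the bidual of $(X,\|\cdot\|')$ has the DPr. Then its dual has the DPr too. Put $Y=X^*$ if $X=C(\Delta)$, and $Y=X^{**}$ if $X=L_1[0,1]$.

In its usual norm, $Y$ is the space of regular measures on a compact space $K$. Fix $k\in K$, and let $Q$ be the rank-one projection $\tau\mapsto\tau(\{k\})\delta_k$. The operator $\mathrm{Id}-2Q$ is an isometry for the usual norm. In the new norm, therefore,
$$c\ge\|\mathrm{Id}-2Q\|'=1+2\|Q\|'\ge3.\qquad∎$$

For a closed subspace $E\subset Z_0$, put
$$X_E=M^{-1}(E)=E\oplus\ker M.$$
By Theorem 8, $X_E$ has (D) in the norm (2).

*Proof of Theorem 3.* Given $E$, use case (C) with $\Gamma=(B_{E^*},w^*)$, and embed $E$ canonically in $Z_0=C(\Gamma)$. For $x\in Z_0$ we have $P_gx=x$, so $|||x|||=3\|x\|_\infty$. Thus $x\mapsto x/3$ embeds $E$ isometrically in $X_E$.

The map $M$ projects $X_E$ onto this copy of $E$. For the constant density $g=1$ we have $MP_1=M$, so
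$$|||Mx|||=3\|Mx\|_\infty=\|M(x+2P_1x)\|_\infty\le|||x|||.$$
Finally, $\Gamma\times\Sigma$ has weight at most $\operatorname{dens}E$. Hence $\operatorname{dens}X_E=\operatorname{dens}E$. ∎

*Proof of Theorem 2.* Recall that each of $C(\Delta)$, $L_1$ and $L_\infty$ is isomorphic to its closed hyperplanes, and that $L_\infty\simeq\ell_\infty$.

(1) By Pełczyński's theorem [15], a separable space containing a copy of $C(\Delta)$ contains a complemented copy. Thus $X\simeq E\oplus C(\Delta)$ with $E$ separable. Use case (C) with $\Gamma=\Delta$, and embed $E$ in $Z_0=C(\Delta)$. Let $H\subset C(\Sigma)$ be the hyperplane of functions with mean zero. Then
$$\ker M=C(\Delta,H)\simeq C(\Delta\times\Sigma)\simeq C(\Delta),$$
so $X\simeq X_E$.

(2) Write $X\simeq E\oplus L_1$ and $E\simeq\ell_1/N$. Use case (L) with $\Gamma=\mathbb N$. Identify $\ell_1$ with the functions in $L_1(\mathbb N\times\Sigma)$ that depend only on the first variable. Then $N^\perp\supset\ker M$, so Theorem 8 gives an equivalent norm with (D) on
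$$L_1(\mathbb N\times\Sigma)/N\simeq(\ell_1/N)\oplus\ell_1(L_1^0)\simeq E\oplus L_1.$$
Here $L_1^0$ is the hyperplane of functions with mean zero in $L_1(\Sigma,\mu)$.

(3) Since $\ell_\infty$ is injective, $X\simeq E\oplus\ell_\infty$ for a closed subspace $E\subset\ell_\infty$. Use case (L) with $\Gamma=\mathbb N$, so that $Z_0=\ell_\infty$. The space $\ker M$ is the $\ell_\infty$-sum of countably many copies of a hyperplane of $L_\infty$. Hence $\ker M\simeq\ell_\infty$ and $X\simeq X_E$. ∎

## 6. An example with the Schur property

This section uses only Section 2. As in the constructions of Bourgain–Rosenthal [3] and Kadets–Werner [12], each generating vector will be only approximately an average of its successors. We adjoin the normalized errors as new generators and split them in the same way.

### 6.1. The space

For each $m\in\mathbb N$, choose a finite $\frac1m$-net $\mathbb T_m$ of $\mathbb T$. A *block of level $m$* is a pair $b=(m,\zeta)$ with $\zeta\in\mathbb T_m$. To such a block we associate

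- *plain letters* $b_j$, for $1\le j\le m^3$;
- *error letters* $b_\sigma$, for $\sigma\in\{-1,1\}^{m^3}$.

All these letters are distinct, and each has the level of its block. Let $W$ be the countable set of finite words in them, including the empty word $\varnothing$.

Let $Y\subset\ell_\infty(W)$, with the supremum norm, consist of the functions $F$ such that
$$F(wb_\sigma)=m\,\mathbb E_j\,\sigma_j\big(F(wb_j)-F(w)\big)\tag{10}$$
for every word $w$, every $m$, every block $b$ of level $m$, and every $\sigma$. The average is over $1\le j\le m^3$.

The space $Y$ is weak\* closed. It is the dual of the separable space
$$X=\ell_1(W)/Y_\perp.$$
Let $e_w\in B_X$ be the image of the unit vector at $w$. The set $\mathcal N=\{\zeta e_w:\zeta\in\mathbb T,\ w\in W\}$ is norming for $Y$.

A word is *plain* if it contains no error letter. A *root* is a word that is empty or ends with an error letter. Every word can be written uniquely as $tv$, with $t$ a root and $v$ plain.

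We shall use two immediate consequences of (10). The indicator $\chi$ of the set of plain words belongs to $Y$. Also, if $F\in Y$ and $w\in W$, then the function $w'\mapsto F(ww')$ belongs to $Y$.

### 6.2. The space $X$ has (D)

Fix $m$, and put $n=m^3$. For $1\le i\le n$, let
$$V_i=\{\zeta e_{wb_i}:\ w\in W,\ \zeta\in\mathbb T_m,\ b=(m,\zeta)\}.$$
Taking all $\sigma_j=1$ in (10) shows that $\|\mathbb E_ie_{wb_i}-e_w\|\le1/m$ for every block $b$ of level $m$. Therefore
$$\mathcal N\subset\mathbb E_iV_i+\tfrac2mB_X.\tag{11}$$

Now let $F\in B_Y$, and fix $i$. Call the letters $b_i$, with $b$ of level $m$, *marked*. Suppose a plain word $v$ contains a marked letter. Let the last one belong to the block $(m,\zeta)$, and let $d$ be the number of letters of level $m$ that follow it. Put
$$\lambda(v)=\max\{0,1-d/m^2\},\qquad\theta(v)=\bar\zeta.$$
If $v$ contains no marked letter, put $\lambda(v)=0$ and $\theta(v)=1$.

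Define a $[0,1]$-valued function $\rho$ on the roots recursively, by $\rho(\varnothing)=0$ and
$$1-\rho(tvb_\sigma)=\big(1-\lambda(v)\big)\big(1-\tfrac12\rho(t)\big).\tag{12}$$
Here and below, $t$ is a root and $v$ is plain. Set
$$A(tv)=\big(1-\tfrac12\rho(t)\big)F(tv)-\tfrac12\rho(t)F(t),$$
$$H(tv)=\big(1-\lambda(v)\big)A(tv)+\lambda(v)\theta(v).$$
Then $|A|\le1$ and $|H|\le1$, and
$$H(t)=(1-\rho(t))F(t),\qquad|H(tv)-F(tv)|\le2\lambda(v)+\rho(t).\tag{13}$$

We show that $H$ nearly satisfies (10). Let $w=tv$, and let $b_j$ be any plain letter. Then
$$H(wb_j)-H(w)=\big(1-\lambda(v)\big)\big(1-\tfrac12\rho(t)\big)\big(F(wb_j)-F(w)\big)+R_j,\tag{14}$$
where
$$R_j=H(wb_j)-\big[(1-\lambda(v))A(wb_j)+\lambda(v)\theta(v)\big].$$
There are three cases.

- If $b$ does not have level $m$, appending $b_j$ changes neither $\lambda$ nor $\theta$. So $R_j=0$.
- If $b$ has level $m$ and $j\ne i$, then $\theta$ is unchanged and $\lambda$ changes by at most $m^{-2}$. So $|R_j|\le2m^{-2}$.
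- If $b$ has level $m$ and $j=i$, then $|R_j|\le2$.

For a block $b$ of any level $k$, define the defect
$$c(wb_\sigma)=k\,\mathbb E_j\sigma_j\big(H(wb_j)-H(w)\big)-H(wb_\sigma),$$
and put $c(\varnothing)=0$. Equations (12)–(14), together with (10) for $F$, give $c(wb_\sigma)=k\,\mathbb E_j\sigma_jR_j$. This vanishes unless $k=m$, so
$$|c|\le m(2m^{-2}+2m^{-3})\le4/m.$$

Define $F_i(tv)=H(tv)+c(t)$. Along plain letters, $F_i$ has the same increments as $H$. By the definition of $c$, it therefore satisfies (10) exactly. Moreover, $H(wb_i)=\bar\zeta$ when $b=(m,\zeta)$. Thus
$$F_i\in Y,\qquad\|F_i\|\le1+\tfrac4m,\qquad|F_i(x)-1|\le\tfrac4m\quad(x\in V_i).\tag{15}$$

It remains to average over $i$. Write $\lambda_i,\rho_i$ to show the dependence on $i$. If $\lambda_i(v)>0$, then $i$ is the index of one of the last $m^2$ letters of level $m$ in $v$. Hence $\mathbb E_i\lambda_i(v)\le1/m$. By (12),
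$$\rho_i(tvb_\sigma)\le\lambda_i(v)+\tfrac12\rho_i(t),$$
so induction gives $\mathbb E_i\rho_i(t)\le2/m$ for every root $t$. From (13) and the bound on $c$,
$$\|\mathbb E_iF_i-F\|\le8/m.\tag{16}$$

Let $U_i=\{F_i:F\in B_Y\}$. By (11), (15) and (16), Lemma 5 applies to $Y$ with $\eta=8/m$. Since $\mathcal N\subset X$, the space $X$ has (D).

### 6.3. The space $X$ has the Schur property

The relations (10) have real coefficients. In the complex case, $X$ is therefore real-isomorphic to the square of the real space defined by the same words and relations. So we may assume in this subsection that the scalars are real.

**Step 1.** *If $F\in B_Y$, $F(\varnothing)=0$ and $a\in[-1,1]$, then there are $F^+,F^-\in B_Y$ with $F^\pm(\varnothing)=a$ and $F^+-F^-=F/2$.*

First let $a=1$. For plain $v$, put
$$F^\pm(v)=1-\tfrac12\max\{\mp F(v),0\}.$$
For $t=vb_\sigma$, with $v$ plain and $b$ of level $m$, define $F^\pm(t)$ by (10). Then $F^+(t)-F^-(t)=F(t)/2$, and
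$$|F^\pm(t)|\le\tfrac m2\,\mathbb E_j|F(vb_j)-F(v)|=\tfrac12\max_{\sigma'}F(vb_{\sigma'})\le\tfrac12.$$
Extend the definition to all words beginning with $t$ by
$$F^\pm(tw)=\tfrac12\big(F^+(t)+F^-(t)\big)\chi(w)\pm\tfrac14F(tw)\qquad(w\in W).$$
This agrees with the previous definition at $w=\varnothing$, has modulus at most $3/4$, and satisfies (10) as a function of $w$. Thus $F^\pm\in B_Y$ have the required properties.

For $a=-1$, use the pair $(-F^-,-F^+)$. Convex combinations of these two pairs give every $a\in[-1,1]$.

**Step 2: gluing.** Call a nonempty finite set $T\subset W$ *saturated* if it is closed under prefixes and, for every word $w$ and block $b$, contains either all or none of the words obtained by appending a letter of $b$ to $w$. Every finite set lies in a saturated set.

Let $T$ be saturated and $G\in B_Y$. For each $w\in T$, let $F_w\in B_Y$ satisfy $F_w(\varnothing)=G(w)$. Write an arbitrary word as $ww'$, where $w$ is its longest prefix in $T$, and define
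$$\widetilde G(ww')=F_w(w').$$
Then $\widetilde G=G$ on $T$. Each relation (10) either involves only words of $T$, or involves words that all have the same longest prefix $w$ in $T$. In the first case it holds because $G\in Y$, and in the second because $F_w\in Y$. Hence $\widetilde G\in B_Y$.

This has two consequences.

(α) Taking $F_w=G(w)\chi$ defines a linear contraction $Q_T:Y\to Y$ of finite rank, with $Q_TG=G$ on $T$.

(β) If $G,F\in B_Y$ and $F$ vanishes on $T$, then there are $G^\pm\in B_Y$, equal to $G$ on $T$, with $G^+-G^-=F/2$. To see this, apply Step 1 for each $w\in T$ to the function $w'\mapsto F(ww')$, with $a=G(w)$, and glue.

**Step 3.** We finish as in the classical Baire category proof of Schur's theorem. Suppose that $(x_k)$ is a weakly null sequence in $X$ with $\|x_k\|=1$. The weak\* closed sets
$$C_p=\{G\in B_Y:\ |G(x_k)|\le\tfrac1{13}\text{ for all }k\ge p\}$$
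cover $B_Y$, so one of them has nonempty relative weak\* interior. On $B_Y$, the weak\* topology is that of pointwise convergence on $W$. Hence there are $p$, $G\in B_Y$ and a saturated set $T$ such that $C_p$ contains every element of $B_Y$ that agrees with $G$ on $T$.

By (β),
$$|F(x_k)|\le\tfrac4{13}\qquad\text{whenever }k\ge p,\ F\in B_Y\text{ and }F|_T=0.\tag{17}$$

Choose $G_k\in B_Y$ with $G_k(x_k)=1$. Since $Q_T$ has finite rank and $(x_k)$ is weakly null, $(Q_TG_k)(x_k)\to0$. The functions $\frac12(G_k-Q_TG_k)$ belong to $B_Y$ and vanish on $T$, and their values at $x_k$ tend to $\frac12$. This contradicts (17).

Thus $X$ has the Schur property. Together with Section 6.2 and Proposition 6, this proves Theorem 4. ∎

## References

1. F. Albiac and N. J. Kalton, *Topics in Banach Space Theory*, Graduate Texts in Mathematics 233, Springer.
2. D. Bilik, V. Kadets, R. Shvidkoy and D. Werner, Narrow operators and the Daugavet property for ultraproducts, *Positivity* 9 (2005).
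3. J. Bourgain and H. P. Rosenthal, Martingales valued in certain subspaces of $L^1$, *Israel J. Math.* 37 (1980).
4. S. Dantas, J. K. Kaasik and Y. Perreau, A strictly convex and smooth Banach space with the Daugavet property, arXiv:2609.12562.
5. S. Dantas, M. Martín and Y. Perreau, The Daugavet property is equivalent to the polynomial Daugavet property, arXiv preprint (2025), revised 2026.
6. L. García-Lirola, A. Procházka and A. Rueda Zoca, A characterisation of the Daugavet property in spaces of Lipschitz functions, *J. Math. Anal. Appl.* 464 (2018).
7. S. Hamad, On the weak operator Daugavet property and poor subspaces, arXiv:2608.11098.
8. S. Hamad, Tensor products and the isomorphic theory of Daugavet spaces, arXiv:2611.02060.
9. Y. Ivakhno, V. Kadets and D. Werner, The Daugavet property for spaces of Lipschitz functions, *Math. Scand.* 101 (2007), 261–279.
10. V. Kadets, M. Martín, A. Rueda Zoca and D. Werner, *Banach Spaces with the Daugavet Property*, preliminary version (2025).
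11. V. Kadets, R. Shvidkoy, G. Sirotkin and D. Werner, Banach spaces with the Daugavet property, *Trans. Amer. Math. Soc.* 352 (2000).
12. V. Kadets and D. Werner, A Banach space with the Schur and the Daugavet property, *Proc. Amer. Math. Soc.* 132 (2004).
13. J. Langemets and G. López-Pérez, Bidual octahedral renormings and strong regularity in Banach spaces, *J. Inst. Math. Jussieu* 20 (2021); arXiv:1902.04170.
14. T. Oikhberg, The Daugavet property of $C^*$-algebras and non-commutative $L_p$-spaces, *Positivity* 6 (2002).
15. A. Pełczyński, On $C(S)$-subspaces of separable Banach spaces, *Studia Math.* 31 (1968).
16. D. Werner, Recent progress on the Daugavet property, *Irish Math. Soc. Bull.* 46 (2001), 77–97.
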